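\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[centering,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
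\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\title[Quenched exponential mixing for random surface diffeomorphisms]{Quenched exponential mixing of relative equilibrium states for smooth random surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed surface and let $\Theta:\Omega\times M\to\Omega\times M$ be a skew product of $\mathcal C^\infty$ diffeomorphisms over an arbitrary invertible ergodic base. We show that if $\Theta$ has positive relative topological entropy, then every ergodic measure of maximal relative entropy has quenched exponential decay of correlations, up to a finite extension of the base. The same is true for the relative equilibrium states of every H\"older potential whose pressure exceeds its largest average. These states are finite in number and satisfy a quenched central limit theorem for suitably scaled observables.
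\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:1}

A random dynamical system is a skew product $\Theta(\omega,x)=(\theta\omega,T_\omega(x))$ over a probability-preserving base $(\Omega,\theta,\PP)$. Since the law $\PP$ of the driving is prescribed, the relevant thermodynamic formalism is a relative one: entropy, or entropy plus the average of a potential, is maximised among the invariant measures that project to $\PP$. The variational principle in this form is due to Ledrappier--Walters, Bogensch\"utz and Kifer \cite{LW,Bo,K2}, and the maximisers are called relative equilibrium states. One would like to know how many there are, and which statistical laws they obey along a typical realisation $\omega$, that is, in the quenched sense.

Much is known when symbolic structure or expansion is built into the model. For factors of subshifts of finite type, Petersen--Quas--Shin bounded the number of ergodic measures of maximal relative entropy \cite{PQS}, and Antonioli--Hong--Quas related relative equilibrium states to the top Oseledets space of a transfer-operator cocycle \cite{AHQ}. There is a quenched theory for random expanding, piecewise expanding and non-uniformly expanding maps \cite{K1,Buz,SSV}. For diffeomorphisms, quenched mixing rates are available for perturbations of Anosov maps \cite{DFGV}, for systems admitting a random tower \cite{ABRV}, and for independent area-preserving surface maps that are expanding on average \cite{DD}. These last results concern SRB measures, and each starts from a hyperbolicity assumption.

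For a single $\mathcal C^\infty$ surface diffeomorphism, positive entropy is enough. Measures of maximal entropy exist by a theorem of Newhouse \cite{N2}. Building on Sarig's coding \cite{Sa}, Buzzi--Crovisier--Sarig showed that finitely many of them are ergodic \cite{BCS1}, and later that these are exponentially mixing up to a period \cite{BCS2,BCS3}. Luo--Yang extended exponential mixing to H\"older potentials whose oscillation is smaller than the topological entropy \cite{LY}.

The relative theory is much less complete. Castro--Froyland proved that a $\mathcal C^{1+\alpha}$ skew product over a transitive Anosov base, with $\PP$ ergodic and fully supported, has at most countably many ergodic hyperbolic measures of maximal relative entropy \cite{CF}. They raise the question of finiteness for surface fibres, and point to the lack of general methods for relative equilibrium states of random diffeomorphisms. Mar\'in--Poletti--Veiga obtained exponential mixing for certain skew products with surface fibres, for measures maximising the total entropy, so that $\PP$ is not prescribed \cite{MPV}. Cohen proved uniqueness and mixing for non-elementary independent compositions of automorphisms of a complex surface \cite{Co}. We know of no quenched rate of mixing that has been derived from positive relative entropy alone.

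In this paper we prove such a rate for every $\mathcal C^\infty$ random surface diffeomorphism, over every invertible ergodic base. This is the relative analogue of the exponential mixing theorem of \cite{BCS3}. The proof uses neither symbolic dynamics nor homoclinic classes, and it has two parts. First, we build a Banach space on which the cocycle that measures the weighted length of iterated curves is quasi-compact. Second, we show that every relative equilibrium state can be read off from the top Oseledets space of this cocycle. The second part is needed because that space may have dimension greater than one and may contain Jordan blocks, so that the usual Perron--Frobenius construction is not available.

Several tools are borrowed. Curves are subdivided by Yomdin's method \cite{Y}, in the bounded-distortion form introduced by Burguet \cite{Bur}. The comparison of entropy with length growth follows \cite{Y,N1,KY}, and the treatment of orbit segments along which a curve does not expand is inspired by the neutral blocks of \cite{BCS2}. Our norm descends from those of Demers--Liverani \cite{DL}, Gou\"ezel--Liverani \cite{GL} and Baladi--Demers \cite{BD}, which rely on invariant cones.

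\subsection*{Structure of the paper} The rest of Section~\ref{sec:1} contains the main results and an application. Section~\ref{sec:2} lists the results that we quote. Section~\ref{sec:3} studies the growth of curves, and Section~\ref{sec:4} uses it to construct the quasi-compact cocycle. In Section~\ref{sec:5} we relate equilibrium states to the top Oseledets space. The main results are proved in Section~\ref{sec:6}.

\subsection{Relative equilibrium states}
In all that follows, $M$ is a closed smooth surface and $\theta$ is an invertible ergodic measure-preserving transformation of a Lebesgue probability space $(\Omega,\PP)$. We consider a measurable skew product
\begin{equation}\label{eq:skew}
\Theta(\omega,x)=(\theta\omega,T_\omega(x)),\qquad T_\omega\in\mathrm{Diff}^\infty(M),\qquad \sup_\omega\|T_\omega^{\pm1}\|_{\mathcal C^r}<\infty\ \text{ for every }r.
\end{equation}
This includes every $\mathcal C^\infty$ skew-product diffeomorphism over a compact manifold, with any ergodic $\PP$, as well as independent compositions drawn from a compact subset of $\mathrm{Diff}^\infty(M)$. We write $T^n_\omega=T_{\theta^{n-1}\omega}\circ\cdots\circ T_\omega$, $S_n\psi=\sum_{j<n}\psi\circ\Theta^j$ and $\psi_\omega=\psi(\omega,\cdot)$. The norm $\|\cdot\|_\alpha$ is the sum of the supremum norm and the $\alpha$-H\"older constant.

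\begin{definition}[Relative entropy]
Let $\mathcal M_\PP(\Theta)$ be the set of $\Theta$-invariant probability measures with marginal $\PP$. The fibre measures of $\mu\in\mathcal M_\PP(\Theta)$ satisfy $(T_\omega)_*\mu_\omega=\mu_{\theta\omega}$. For a finite Borel partition $\xi$ of $M$ put $\xi^\omega_n=\bigvee_{j=0}^n(T^j_\omega)^{-1}\xi$ and
$$h_\mu(\xi)=\lim_{n\to\infty}\frac1n\int H_{\mu_\omega}(\xi^\omega_n)\,\d\PP,\qquad h_\mu=h_\mu(\Theta\mid\PP)=\sup_\xi h_\mu(\xi).$$
\end{definition}

\begin{definition}[Relative equilibrium states]
An \emph{$\alpha$-H\"older potential}, $0<\alpha\le1$, is a measurable $\phi:\Omega\times M\to\R$ with $\sup_\omega\|\phi_\omega\|_\alpha<\infty$. Its \emph{relative pressure} is
$$P(\phi)=\sup\Big\{h_\mu+\int\phi\,\d\mu;\ \mu\in\mathcal M_\PP(\Theta)\Big\},$$
and a measure attaining the supremum is a \emph{relative equilibrium state}. For $\phi=0$ we get the relative topological entropy $h_{\rm top}(\Theta\mid\PP)=P(0)$ and the \emph{measures of maximal $\PP$-relative entropy}.
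\end{definition}

\begin{definition}
A measurable $K:\Omega\to(0,\infty)$ is \emph{tempered} if $\frac1n\log K(\theta^n\omega)\to0$ almost surely as $n\to\pm\infty$.
\end{definition}

\subsection{Main results}

\begin{maintheorem}\label{thm:A}
Let $\Theta$ be as in \eqref{eq:skew} and let $\phi$ be an $\alpha$-H\"older potential such that
\begin{equation}\label{eq:H}
P(\phi)>\sup_{\mu\in\mathcal M_\PP(\Theta)}\int\phi\,\d\mu .
\end{equation}
Then the set of ergodic relative equilibrium states of $\phi$ is nonempty and finite. For each such state $\mu$ there are a measurable partition $\{A^1,\dots,A^p\}$ of $\Omega\times M$, permutations $\pi_\omega$ of $\{1,\dots,p\}$, a constant $c>0$ and a tempered function $K$ such that, for $\PP$-a.e.\ $\omega$ and every $i$:
\begin{enumerate}
\item $\mu^i_\omega:=p\,\mu_\omega|_{A^i_\omega}$ is a probability measure, and $(T_\omega)_*\mu^i_\omega=\mu^{\pi_\omega(i)}_{\theta\omega}$;
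\item for all $\varphi,\psi\in\mathcal C^\alpha(M)$ and $n\ge0$,
$$\Big|\int\varphi\cdot\psi\circ T^n_\omega\,\d\mu^i_\omega-\int\varphi\,\d\mu^i_\omega\int\psi\circ T^n_\omega\,\d\mu^i_\omega\Big|\le K(\omega)\,e^{-cn}\,\|\varphi\|_\alpha\|\psi\|_\alpha .$$
\end{enumerate}
\end{maintheorem}

For $\phi=0$, condition \eqref{eq:H} says that the relative topological entropy is positive. We therefore have the following.

\begin{maincorollary}\label{cor:B}
Let $\Theta$ be as in \eqref{eq:skew} with $h_{\rm top}(\Theta\mid\PP)>0$. Then each of the finitely many ergodic measures of maximal $\PP$-relative entropy has quenched exponential decay of correlations for H\"older observables, up to a finite extension of the base, in the sense of \textup{(1)} and \textup{(2)}.
\end{maincorollary}

\begin{maintheorem}\label{thm:C}
For each $\mu$ as in Theorem~\ref{thm:A} there is a tempered $K'\ge1$ with the following property. Let $\psi:\Omega\times M\to\R$ be measurable with $\sup_\omega K'(\omega)\|\psi_\omega\|_\alpha<\infty$, and let $e_n$ and $\sigma_n^2$ be the mean and the variance of $S_n\psi(\omega,\cdot)$ under $\mu^i_\omega$. There is a constant $\sigma^2\ge0$ such that $\sigma_n^2/n\to\sigma^2$ for a.e.\ $\omega$ and every $i$. If $\sigma^2>0$, then for a.e.\ $\omega$ and every $i$,
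$$\sup_{y\in\R}\Big|\mu^i_\omega\Big\{\frac{S_n\psi(\omega,\cdot)-e_n}{\sigma_n}\le y\Big\}-\frac1{\sqrt{2\pi}}\int_{-\infty}^ye^{-s^2/2}\,\d s\Big|=O(n^{-1/2}).$$
\end{maintheorem}

Condition \eqref{eq:H} holds whenever $\sup\phi-\inf\phi<h_{\rm top}(\Theta\mid\PP)$. When $\Omega$ is a point, the permutation is cyclic, and Theorem~\ref{thm:A} gives another proof of exponential mixing up to a period for the surface diffeomorphisms and potentials treated in \cite{BCS3} and \cite[Theorem A]{LY}.

The hypotheses cannot simply be dropped. The identity map shows that \eqref{eq:H} is needed, and the product of an Anosov map of $\mathbb T^2$ with an irrational rotation shows that Corollary~\ref{cor:B} fails in dimension three.

The finite extension cannot be replaced by a period. Let $f$ have exactly two ergodic measures of maximal entropy $\nu_1,\nu_2$, both mixing and exchanged by an involution $J$ that commutes with $f$. Choose $T_\omega\in\{f,J\circ f\}$ by independent fair coin tosses. Then $\PP\otimes\frac12(\nu_1+\nu_2)$ is an ergodic measure of maximal relative entropy with $p=2$, and the $\pi_\omega$ are independent. This imitates an example of Buzzi for expanding maps \cite{Buz}.

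Neither $K$ nor $K'$ can be taken constant in general. Let $T_\omega$ be the identity or the cat map of $\mathbb T^2$, according to an ergodic process, and let $\mu_\omega$ be Lebesgue measure. The autocorrelation of $\cos2\pi x_1$ equals $1/2$ until the cat map is first applied, and vanishes afterwards. If this waiting time has infinite mean, then $K$ is unbounded and $\sigma_n^2/n\to\infty$. The scaling in Theorem~\ref{thm:C} is the one used by Dragi\v cevi\'c--Sedro for expanding on average cocycles \cite{DS}.

We do not treat finite smoothness, so the countability theorem of \cite{CF} is not contained in ours. Nor do we address uniqueness, or the tail of $K$ when the base mixes rapidly.

\subsection{An application of Corollary~\ref{cor:B}}
Consider the randomly kicked standard map of $\mathbb T^2$,
$$T_\omega(x_1,x_2)=\big(2x_1-x_2+k\cos(2\pi x_1)+f(\omega),\ x_1\big)\pmod 1 .$$
For smooth kicks driven by the cat map, fully supported $\PP$ and large $k$, it is shown in \cite{CF} that there are at most countably many ergodic measures of maximal relative entropy.

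\begin{proposition}\label{prop:example}
Let $k\ge4$, let $(\Omega,\theta,\PP)$ be any invertible ergodic base and let $f:\Omega\to\mathbb S^1$ be measurable. Then $h_{\rm top}(\Theta\mid\PP)\ge\log2$. Hence Corollary~\ref{cor:B} and Theorem~\ref{thm:C} apply to every ergodic measure of maximal $\PP$-relative entropy.
\end{proposition}

\section{Entropy, Lyapunov exponents and operator cocycles}\label{sec:2}

In this section we fix conventions and state the results that we use from the literature. A general reference for random dynamics is \cite{KL}.

Embed $M$ in some $\R^D$, with the induced Riemannian metric and the Euclidean distance. Let $\wh M\subset\R^D\times\R\mathrm P^{D-1}$ be the bundle of tangent lines, with the maximum distance, and let $\wh T_\omega$ and $\wh\Theta$ be the induced maps. Functions on $M$ are regarded as functions on $\wh M$.

From now on we replace $\alpha$ by $\alpha/2$. The observables in the main theorems then belong to
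$$\cC:=\text{the closure of }\mathcal C^\infty(M)\text{ in }\mathcal C^\alpha(M),$$
which is a separable Banach algebra. Let $\mathcal H$ be the space of measurable $\psi:\Omega\times\wh M\to\R$ with $\sup_\omega\|\psi_\omega\|_\alpha<\infty$. It contains the functions
$$a(\omega,x,\R v)=\log|\mathrm D_xT_\omega v|\quad(|v|=1),\qquad b=\log|\det \mathrm D_xT_\omega|-a .$$
Thus $e^{S_na}$ is the expansion of $\mathrm DT^n_\omega$ along a line, and $e^{S_nb}$ is its expansion on the quotient by that line.

\subsection{Entropy and exponents}
Let $B^\omega_n(x,\rho)=\{y;\ |T^j_\omega y-T^j_\omega x|\le\rho\text{ for }0\le j\le n\}$, and define Bowen balls in $\wh M$ in the same way. A set is \emph{$(\omega,n,\rho)$-separated} if none of its points lies in the Bowen ball of another. Let $\mathcal S_n(\omega,\psi,\rho)$ be the supremum of $\sum_{x\in F}e^{S_n\psi(\omega,x)}$ over such sets $F$.

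\begin{theorem}[{\cite{Bo,K2,Z,BC}}]\label{thm:entropy}
The following hold.
\begin{enumerate}
\item[(i)] On $M$ and on $\wh M$, for every H\"older potential $\psi$ and a.e.\ $\omega$,
$$\lim_{\rho\to0}\limsup_{n\to\infty}\frac1n\log\mathcal S_n(\omega,\psi,\rho)=\sup_\mu\Big(h_\mu+\int\psi\,\d\mu\Big).$$
The supremum may be restricted to ergodic measures with marginal $\PP$, because $h_\mu$ is the average of the entropies of the ergodic components of $\mu$.
\item[(ii)] If $\mu\in\mathcal M_\PP(\Theta)$ is ergodic, then $\mu$-almost everywhere
$$\lim_{\rho\to0}\liminf_{n\to\infty}-\frac1n\log\mu_\omega(B^\omega_n(x,\rho))=h_\mu,\qquad\lim_{n\to\infty}-\frac1n\log\mu_\omega(\xi^\omega_n(x))=h_\mu(\xi).$$
\item[(iii)] Every sequence in $\mathcal M_\PP(\Theta)$ has a subsequence $\mu_k$ that converges to some $\mu\in\mathcal M_\PP(\Theta)$ against all bounded measurable functions continuous in $x$. If $\mu(\Omega\times\partial\xi)=0$, then $\limsup_kh_{\mu_k}(\xi)\le h_\mu(\xi)$.
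\item[(iv)] If $\wh\mu\in\mathcal M_\PP(\wh\Theta)$ projects to $\mu$, then $h_{\wh\mu}=h_\mu$.
\end{enumerate}
\end{theorem}

Item (iv) is the Abramov--Rokhlin formula \cite{BC}, together with the fact that separated sets for a sequence of circle homeomorphisms grow at most linearly. The next statement combines Ruelle's inequality for $\Theta$ and $\Theta^{-1}$ with the stable manifold theorem.

\begin{theorem}[{\cite{BB,Ru,KL}}]\label{thm:pesin}
Let $\mu\in\mathcal M_\PP(\Theta)$ be ergodic with $h_\mu>0$. Its fibre Lyapunov exponents satisfy $\lambda^+\ge h_\mu$ and $\lambda^-\le-h_\mu$. For $\mu$-a.e.\ $(\omega,x)$, the point $x$ lies on an embedded $\mathcal C^1$ arc $\Gamma$ with $\operatorname{diam}T^n_\omega\Gamma\to0$.
\end{theorem}

By Oseledets' theorem, every ergodic lift $\wh\mu$ of such a $\mu$ satisfies
\begin{equation}\label{eq:lifts}
\Big(\int a\,\d\wh\mu,\int b\,\d\wh\mu\Big)\in\{(\lambda^+,\lambda^-),(\lambda^-,\lambda^+)\}.
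\end{equation}

We fix a potential $\phi$ satisfying \eqref{eq:H} and subtract a constant from it, so that
$$P(\phi)=0,\qquad\Delta:=-\sup_\mu\int\phi\,\d\mu>0 .$$
We also fix $\Lambda\ge\max\{1,\Delta\}$ such that all the maps $T_\omega^{\pm1}$ are $e^\Lambda$-Lipschitz. Then $|a|,|b|\le\Lambda$.

Put $U_n(\omega)=\max_xe^{S_n\phi(\omega,x)}$ and $\phi^*=\lim\frac1n\int\log U_n\,\d\PP$. By Kingman's theorem and Theorem~\ref{thm:entropy}(i), $N\phi^*\le P(N\phi)\le P(0)-N\Delta$ for all $N$. As $P(0)\le\Lambda$, this gives $\phi^*\le-\Delta$. For every $k$ we have $\log U_{n-j}(\theta^j\omega)\le\frac1k\sum_{i=j}^{n-1}\log U_k(\theta^i\omega)+2k\|\phi\|_\infty$. Birkhoff's theorem therefore gives, almost surely,
\begin{equation}\label{eq:U}
U_{n-j}(\theta^j\omega)\le e^{-\Delta(n-j)+o(n)}\quad\text{uniformly in }0\le j\le n .
\end{equation}

\subsection{Operator cocycles}
Let $\cB$ be a separable Banach space and let $(\cL_\omega)$ be uniformly bounded operators on $\cB$ such that $\omega\mapsto\cL_\omega u$ is measurable for each $u$. The products $\cL^n_\omega=\cL_\omega\cL_{\theta\omega}\cdots\cL_{\theta^{n-1}\omega}$ form a cocycle over $\theta^{-1}$. Let $\|A\|_{\rm ic}$ be the infimum of the $\rho$ such that the image of the unit ball under $A$ is covered by finitely many balls of radius $\rho$. The limits
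$$\lambda=\lim\frac1n\log\|\cL^n_\omega\|,\qquad\kappa=\lim\frac1n\log\|\cL^n_\omega\|_{\rm ic}$$
exist and are almost surely constant.

\begin{theorem}[{\cite{GTQ}}]\label{thm:MET}
Assume that $\kappa<\lambda$. There is a measurable family of projections $\Pi_\omega$, with tempered norms, onto spaces $E_\omega$ of constant finite positive dimension, such that $\cL_\omega\Pi_{\theta\omega}=\Pi_\omega\cL_\omega$. The map $\cL^n_\omega:E_{\theta^n\omega}\to E_\omega$ has an inverse $\cL^{-n}_\omega$, the function $\log\|\cL^{-1}_\omega\|$ is integrable, and for some $\lambda'<\lambda$, almost surely,
$$\lim\frac1n\log\|\cL^{-n}_\omega\|=-\lambda,\qquad\limsup\frac1n\log\big\|\cL^n_\omega|_{\ker\Pi_{\theta^n\omega}}\big\|\le\lambda' .$$
\end{theorem}

In \cite{GTQ} the growth rates are stated for individual vectors along orbits of $\theta^{-1}$. The bound on $\ker\Pi$ follows by uniform boundedness, and because the limit in Kingman's theorem does not depend on the direction of time. On $E$ all exponents equal $\lambda>-\infty$. Hence the logarithm of the determinant, and then $\log\|\cL_\omega^{-1}\|$, is integrable, and the invertible Oseledets theorem applies there.

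\begin{lemma}\label{lem:tempered}
Let $K:\Omega\to(0,\infty)$ be measurable. If $\log K-\log K\circ\theta$ is bounded above, or below, by an integrable function, then $K$ is tempered.
\end{lemma}
\begin{proof}
By Birkhoff's theorem $\frac1n\log K\circ\theta^n$ has almost sure limits in $[-\infty,\infty]$ as $n\to\pm\infty$, and it tends to $0$ in probability.
\end{proof}

\section{The growth of curves}\label{sec:3}

The goal of this section is Theorem~\ref{thm:gap}. It says that along most of an iterated curve, weighted by $e^{S_n\phi}$, the transverse direction has been contracted.

\subsection{Admissible curves}

\begin{definition}
Let $r\ge2$ and $0<\e\le1$. A $\mathcal C^r$ curve $\gamma:[0,1]\to M$ is \emph{bounded} if $|\gamma^{(j)}(s)|\le|\gamma'(s)|\neq0$ for all $s$ and $2\le j\le r$. It is \emph{admissible} if moreover $|\gamma'|\le\e$. We write $\mathbf t_\gamma$ for the unit tangent and $\wh\gamma$ for the lift to $\wh M$. For a map $F$ on $[0,1]$ and an interval $I\subset[0,1]$, we write $F_I$ for $F$ composed with the increasing affine bijection $[0,1]\to I$.
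\end{definition}

Both classes are preserved by $\gamma\mapsto\gamma_I$. If $\gamma$ is bounded, then $\log|\gamma'|$ and $\mathbf t_\gamma$ are $1$-Lipschitz. Hence its speed varies by a factor of at most $3$, and each chord is at least half as long as its arc. By the chain rule, for each $n$ there is $N_n$ such that
\begin{equation}\label{eq:crude}
(T^n_\omega\gamma)_I\text{ is admissible whenever $\gamma$ is admissible and }|I|\le1/N_n .
\end{equation}
Similarly, every $\mathcal C^\infty$ immersed curve can be cut into finitely many admissible ones, whatever $r$ and $\e$ are.

The following is a variant of the reparametrisation lemma of \cite{Bur}. We include a proof.

\begin{lemma}\label{lem:yomdin}
For every $\delta>0$ there are $r$, $m$ and $\e\le e^{-\Lambda m}$ with the following property. For every $\omega$ and every admissible $\gamma$, one can cut $[0,1]$ into at most $e^{\delta m}/30$ intervals $J$ such that each $(T^m_\omega\gamma)_J$ is bounded.
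\end{lemma}
\begin{proof}
Let $\zeta=T^m_\omega\gamma$ and $v=\max|\gamma'|$. Extend $T^m_\omega$ to a neighbourhood of $M$ by composing it with the nearest-point projection. For $1\le j\le r$ the chain rule gives $|\zeta^{(j)}|\le e^{\Lambda m}v+C_{r,m}v^2$, which is at most $2e^{\Lambda m}v$ once $\e$ is small in terms of $r$ and $m$. Put $k=r-1$, $R=6e^{2\Lambda m}$ and $q=3e^{\Lambda m}\zeta'/v$. Then $1\le|q|\le R$ and $|q^{(k)}|\le R$. The curve $\zeta_J$ is bounded as soon as $|J|^j|q^{(j)}|\le|q|$ on $J$ for $1\le j\le k$.

Cut $[0,1]$ into $\lceil(2R)^{1/k}\rceil$ equal intervals and rescale the variable on one of them to $[0,1]$. Now $|q^{(k)}|\le\frac12$. So the Taylor polynomial $Q$ of $q$ of degree $k-1$ satisfies $|(q-Q)^{(j)}|\le\frac12$ for $0\le j\le k$, and $\frac12\le|Q|\le\frac32|q|$.

Let $\mathcal Z$ be the set of complex zeros of the polynomial $|Q|^2$. Bisect $[0,1]$ repeatedly, stopping at $J$ when $\operatorname{dist}(J,\mathcal Z)\ge|J|$ or $|J|\le1/R$. At most $6k$ intervals of each generation are bisected, so we end with at most $C_r\log R$ intervals. In the first case $|Q|$ varies on $J$ by a factor of at most $2^k$, and Markov's inequality on $J$ gives $|J|^j|Q^{(j)}|\le C_r|Q|$. In the second case Markov's inequality on $[0,1]$ gives $|J|^j|Q^{(j)}|\le C_r$. In both cases $|J|^j|q^{(j)}|\le C_r'|q|$ on $J$ for $1\le j\le k$, and it remains to cut $J$ into $\lceil C'_r\rceil$ equal parts.

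In total we used at most $C_r''R^{1/k}\log R$ intervals. Choose $r$ with $2\Lambda/k<\delta$, then $m$ large, then $\e$ small.
\end{proof}

Fix $0<\delta\le\Delta/4$ and the corresponding $r,m,\e$. Constants $C$ may depend on these and on the potentials involved, but not on $\omega$, $n$ or the curves. Constants $C_n$ and $O_n(\cdot)$ may also depend on $n$.

For an admissible $\gamma$ and $n\in m\N$ we define a partition $\cP_n=\cP_n(\omega,\gamma)$ of $[0,1]$ into intervals $I$ such that $(T^n_\omega\gamma)_I$ is admissible. Start from $\cP_0=\{[0,1]\}$. Given $I\in\cP_n$, apply Lemma~\ref{lem:yomdin} to $(T^n_\omega\gamma)_I$ and $\theta^n\omega$. If one of the resulting bounded curves has maximal speed $v\le\e$, we keep its interval and call it a \emph{short} child of $I$. Otherwise we cut the interval into $\lceil v/\e\rceil$ equal parts, called \emph{long} children; their curves have speed in $[\e/6,\e]$. These partitions have three properties.

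\begin{enumerate}
\item[(P1)] Each interval has at most $e^{\delta m}$ short children, and $\#\cP_n\le C_n$.
\item[(P2)] For each $x$, at most $e^{\delta n}$ intervals $I\in\cP_n$ are such that $\gamma(I)$ meets $B^\omega_n(x,\e)$. Indeed, a bounded curve meets a ball of radius $\e$ within an arc of length $4\e$, hence in at most $30$ long parts. So each generation multiplies the count by at most $e^{\delta m}$.
\item[(P3)] For $I\in\cP_n$ and $0\le j\le n$, the curve $(T^j_\omega\gamma)_I$ has speed at most $1$ and its lift is $C$-Lipschitz. Consequently, if $\psi\in\mathcal H$ and $I'\subset I$ with $|I'|\le n^{-1/\alpha}|I|$, then $S_n\psi(\omega,\wh\gamma_{I'}(\cdot))$ has $\alpha$-H\"older constant at most $C$.
\end{enumerate}

\subsection{Weighted length and pressure}
For $\psi\in\mathcal H$ define
\begin{align*}
L_n(\omega,\gamma,\psi)&=\int_0^1e^{S_n(\phi+\psi)(\omega,\wh\gamma(s))}\,|(T^n_\omega\gamma)'(s)|\,\d s,\\
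\Sigma_n(\omega,\gamma,\psi)&=\sum_{I\in\cP_n(\omega,\gamma)}\ \max_{s\in I}\ e^{S_n(\phi+\psi)(\omega,\wh\gamma(s))}\qquad(n\in m\N).
\end{align*}
Let $L_n(\omega,\psi)$ be the supremum of $L_n(\omega,\gamma,\psi)$ over admissible $\gamma$. It is measurable, since a countable $\mathcal C^1$-dense family of curves suffices. For positive random variables $X_n$ we write
$$\gr(X_n)=\operatorname*{ess\,sup}_\omega\ \limsup_n\tfrac1n\log X_n(\omega),\qquad\text{and we put}\quad\ell(\psi)=\gr(L_n(\cdot,\psi)).$$
As $L_{n+1}\le CL_n$, the rate $\ell(\psi)$ may be computed along multiples of any fixed integer.

\begin{lemma}\label{lem:Z}
For $n\in m\N$, $n>0$, and admissible $\gamma$,
$$L_n(\omega,\gamma,\psi)\le\Sigma_n(\omega,\gamma,\psi)\le Z_n(\omega,\psi):=Cn^{1/\alpha}\sum_{j=0}^nL_j(\omega,\psi)\,e^{(\delta+\|\psi\|_\infty)(n-j)}\,U_{n-j}(\theta^j\omega).$$
If $\|\psi\|_\infty\le\Delta/2$, then $\gr(Z_n(\cdot,\psi))\le\max\{\ell(\psi),-\Delta/4\}$.
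\end{lemma}
\begin{proof}
The first inequality holds because admissible curves have length at most $1$. For the second, group the intervals of $\cP_n$ by their last long ancestor $I\in\cP_j$, $j\le n$, taking $j=0$ if there is none. By (P1) each group has at most $e^{\delta(n-j)}$ members. On each of them the weight is at most $e^{\|\psi\|_\infty(n-j)}U_{n-j}(\theta^j\omega)\max_Ie^{S_j(\phi+\psi)}$. If $I$ is long, then $(T^j_\omega\gamma)_I$ has speed at least $\e/6$, and (P3) gives
$$\max_Ie^{S_j(\phi+\psi)}\le Cn^{1/\alpha}\int_Ie^{S_j(\phi+\psi)}\,|(T^j_\omega\gamma)'|\,\d s .$$
Now sum over $I$ and $j$, noting that $L_0$ is a positive constant. The last assertion follows from \eqref{eq:U}.
\end{proof}

\begin{proposition}\label{prop:pressure}
\begin{enumerate}
\item[(i)] For $\psi\in\mathcal H$ we have $\ell(\psi)\le\delta+\sup\big(h_\mu+\int(\phi+\psi)\,\d\wh\mu\big)$, where $\wh\mu$ ranges over the ergodic elements of $\mathcal M_\PP(\wh\Theta)$ and $\mu$ is the projection of $\wh\mu$. In particular $\ell(0)\le\delta$.
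\item[(ii)] Let $\mu\in\mathcal M_\PP(\Theta)$ be ergodic with $h_\mu>0$, and let $\psi$ be an $\alpha$-H\"older potential on $\Omega\times M$ with $\|\psi\|_\infty\le\Delta/2$. Then
$$h_\mu+\int(\phi+\psi)\,\d\mu\le\max\{\ell(\psi),-\Delta/4\}.$$
\item[(iii)] For such $\mu$ and every finite Borel partition $\xi$ of diameter at most $\e/2$, we have $h_\mu\le h_\mu(\xi)+\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $\rho\le\e$ and let $F\subset\wh M$ be a maximal $(\omega,n,\rho)$-separated set. Assign to each $I\in\cP_n$ a point of $F$ whose Bowen ball contains a point of $\wh\gamma(I)$ of maximal weight. By (P2), each point of $F$ is used at most $e^{\delta n}$ times. Hence $\Sigma_n(\omega,\gamma,\psi)\le e^{(\delta+C\rho^\alpha)n}\mathcal S_n(\omega,\phi+\psi,\rho)$, and Theorem~\ref{thm:entropy}(i),(iv) applies.

(ii) and (iii). Fix a countable family of admissible curves that meets every arc in $M$, for instance pieces of the rational coordinate lines of an atlas. Let $\eta>0$. By Theorem~\ref{thm:pesin}, for every $\rho>0$ and $\mu$-a.e.\ $(\omega,x)$, the set $\bigcap_nB^\omega_n(x,\rho)$ contains an arc, so it meets one of these curves.

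Using Theorem~\ref{thm:entropy}(ii) and Birkhoff's theorem, we find $\rho<\min\{\eta,\e/2\}$ and a positive measure set of $\omega$ for which the following holds. There are an admissible $\gamma$, an integer $n_0$ and a set $A\subset M$ of positive outer $\mu_\omega$-measure such that each $x\in A$ has a point $y(x)\in\gamma([0,1])\cap\bigcap_nB^\omega_n(x,\rho)$ and satisfies, for $n\ge n_0$,
$$\mu_\omega(B^\omega_n(x,3\rho))\le e^{-n(h_\mu-\eta)},\qquad\mu_\omega(\xi^\omega_n(x))\ge e^{-n(h_\mu(\xi)+\eta)},$$
$$\tfrac1nS_n(\phi+\psi)(\omega,x)\ge\int(\phi+\psi)\,\d\mu-\eta .$$
Let $\mathcal Q_n$ be the set of $I\in\cP_n$ such that $\gamma(I)$ meets $y(A)$. Cut each of them into $\lceil1/\rho\rceil$ equal parts. By (P3), the points $x\in A$ for which $y(x)$ comes from a given part lie in one ball $B^\omega_n(x_0,3\rho)$ with $x_0\in A$. Therefore $\#\mathcal Q_n\ge e^{n(h_\mu-2\eta)}$ for large $n$.

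Evaluating the weights at the points $y(x)$ gives
$$\tfrac1n\log\Sigma_n(\omega,\gamma,\psi)\ge h_\mu+\int(\phi+\psi)\,\d\mu-3\eta-C\eta^\alpha,$$
and (ii) follows from Lemma~\ref{lem:Z}. On the other hand, $A$ meets at most $e^{n(h_\mu(\xi)+\eta)}$ atoms of $\xi^\omega_n$, and $y$ maps the points of $A$ in one atom into one Bowen ball of radius $\e$. By (P2), $\#\mathcal Q_n\le e^{n(h_\mu(\xi)+\eta+\delta)}$, which gives (iii).
\end{proof}

\begin{corollary}\label{cor:exist}
The potential $\phi$ has an ergodic relative equilibrium state, and $\ell(0)\ge0$. For a.e.\ $\omega$, every $\mathcal C^\infty$ immersed curve $\gamma$ satisfies $L_n(\omega,\gamma,0)\le e^{o(n)}$.
\end{corollary}
\begin{proof}
Take ergodic $\mu_k$ with $h_{\mu_k}+\int\phi\,\d\mu_k\to0$ and $\mu_k\to\mu$. Eventually $h_{\mu_k}\ge\Delta/2$. Given $\delta$, choose $\xi$ of diameter at most $\e/2$ with $\mu(\Omega\times\partial\xi)=0$. Proposition~\ref{prop:pressure}(iii) and Theorem~\ref{thm:entropy}(iii) give $h_\mu\ge\limsup h_{\mu_k}-\delta$. As $\delta$ is arbitrary, $\mu$ is an equilibrium state, and so is almost every ergodic component of $\mu$. Equilibrium states have entropy at least $\Delta$, so Proposition~\ref{prop:pressure}(ii) gives $\ell(0)\ge0$. Finally, for every $\delta$ a $\mathcal C^\infty$ immersed curve is a finite union of admissible curves, so its growth rate is at most $\delta$.
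\end{proof}

\subsection{Transverse contraction}
We now fix the parameters for the rest of the paper:
\begin{equation}\label{eq:parameters}
\beta=\frac{\Delta^2}{6\Lambda^2},\qquad t=\frac{\alpha\beta}2,\qquad\delta=\frac{t\Delta}4 .
\end{equation}
Note that $\beta\le1/6$, $t\le1/12$ and $t\Lambda\le\Delta/12$.

\begin{theorem}\label{thm:gap}
We have $\gr(Z_n(\cdot,tb))\le-\delta$.
\end{theorem}
\begin{proof}
The variational principle alone is not enough, because $b$ has positive average for lifts to the stable direction. We penalise those lifts, and show that the penalty costs nothing along curves. Put $t'=6t\Lambda/\Delta$, so that $t'\le\frac12$ and $t'\Lambda\le\Delta/2$. For $k\in m\N$, $k>0$, let $a_k^-=\max\{0,-S_ka\}\in\mathcal H$.

\step{1}{The variables $Y_k=Z_k(\cdot,0)+Z_k(\cdot,-t'a)$ satisfy $\limsup_k\frac1k\int\log Y_k\,\d\PP\le\delta$.}

Since $|(T^n_\omega\gamma)'|=e^{S_na}|\gamma'|$, H\"older's inequality gives $L_n(\omega,-t'a)\le L_n(\omega,0)^{1-t'}U_n(\omega)^{t'}$. Thus $\ell(-t'a)\le\delta$, and $\gr(Y_k)\le\delta$ by Lemma~\ref{lem:Z}. The functions $\frac1k\log Y_k$ are uniformly bounded, so Fatou's lemma applies.

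\step{2}{We have $\ell(\frac{t'}ka_k^-)\le\frac1k\int\log Y_k\,\d\PP$.}

Let $n=qk$. Splitting $S_na^-_k$ by residues modulo $k$ and using H\"older's inequality, we get $L_n(\omega,\gamma,\frac{t'}ka_k^-)\le\prod_{l<k}X_l^{1/k}$, where
$$X_l=\int_0^1\exp\Big(S_n\phi+t'\sum_{i<q}a_k^-\circ\wh\Theta^{l+ik}\Big)(\omega,\wh\gamma(s))\ |(T^n_\omega\gamma)'(s)|\,\d s .$$
At the cost of a factor $C_k$ we may replace $S_n\phi$ by $S_n\phi\circ\Theta^l$ and $T^n_\omega$ by $T^{n+l}_\omega$. Cut $T^l_\omega\gamma$ into $N_l$ admissible curves by \eqref{eq:crude}, and then apply the partitions $\cP_k$ successively $q$ times. Since $e^{S_k\phi+t'a_k^-}\le e^{S_k\phi}+e^{S_k(\phi-t'a)}$, Lemma~\ref{lem:Z} gives $X_l\le C_k\prod_{i<q}Y_k(\theta^{l+ik}\omega)$. Hence $L_n(\omega,\frac{t'}ka_k^-)\le C_k\prod_{j<n}Y_k(\theta^j\omega)^{1/k}$, and Birkhoff's theorem finishes the step.

\step{3}{The function $\psi_k=2tb-\frac{t'}ka_k^-$ satisfies $\ell(\psi_k)\le\delta-t\Delta$.}

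By Proposition~\ref{prop:pressure}(i), it suffices to show that $F:=h_\mu+\int(\phi+\psi_k)\,\d\wh\mu\le-t\Delta$ for ergodic $\wh\mu$. If $h_\mu\le\Delta/2$, then $F\le-\Delta/2+2t\Lambda\le-\Delta/3$. Otherwise $\lambda^-\le-\Delta/2$ by Theorem~\ref{thm:pesin}, and we use $h_\mu+\int\phi\,\d\mu\le0$ together with \eqref{eq:lifts}. If $\int b\,\d\wh\mu=\lambda^-$, then $F\le2t\lambda^-\le-t\Delta$. If $\int a\,\d\wh\mu=\lambda^-$, then $\frac1k\int a_k^-\,\d\wh\mu\ge\Delta/2$, and $F\le2t\Lambda-t'\Delta/2=-t\Lambda\le-t\Delta$.

\medskip
Finally, $tb=\frac12\psi_k+\frac12\cdot\frac{t'}ka_k^-$. By the Cauchy--Schwarz inequality and Steps 1--3, letting $k\to\infty$, we obtain $\ell(tb)\le\delta-t\Delta/2=-\delta$. Lemma~\ref{lem:Z} concludes the proof.
\end{proof}

\section{A quasi-compact transfer operator cocycle}\label{sec:4}

For $u\in\mathcal C^\alpha(\wh M)$ define
$$\cL_\omega u=e^{\phi_\omega+a_\omega}\,u\circ\wh T_\omega,\qquad\text{so that}\quad\cL^n_\omega u=e^{S_n(\phi+a)(\omega,\cdot)}\,u\circ\wh T^n_\omega .$$
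For an immersed curve $\gamma$ and a function $g$ on $[0,1]$ put $\langle u,(\gamma,g)\rangle=\int_0^1g\cdot(u\circ\wh\gamma)\,|\gamma'|\,\d s$. In particular $\langle\cL^n_\omega1,(\gamma,1)\rangle=L_n(\omega,\gamma,0)$. In this section we prove the following theorem.

\begin{theorem}\label{thm:qc}
There is a separable Banach space $\cB$, containing $\mathcal C^\alpha(\wh M)$ continuously and densely, such that:
\begin{enumerate}
\item $|\langle u,(\gamma,1)\rangle|\le\|u\|$ for every admissible $\gamma$;
\item $\|\varphi u\|\le C_0\|\varphi\|_\alpha\|u\|$ for $\varphi\in\mathcal C^\alpha(M)$;
\item the $\cL_\omega$ extend to uniformly bounded operators on $\cB$, and $\omega\mapsto\cL_\omega u$ is measurable for each $u$;
\item the cocycle $\cL^n_\omega$ has $\lambda=0$ and $\kappa\le-\delta$.
\end{enumerate}
\end{theorem}

\subsection{The Banach space}
Let $\mathcal W$ be the set of pairs $W=(\gamma,g)$ with $\gamma$ admissible and $\|g\|_\alpha\le1$. We give it the pseudometric
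$$\operatorname{dist}(W,\wt W)=\inf_\tau\Big(\|\gamma\circ\tau-\wt\gamma\|_\infty^{\alpha/2}+\|g\circ\tau-\wt g\|_\infty\Big),$$
where $\tau$ ranges over the increasing homeomorphisms of $[0,1]$. By the Arzel\`a--Ascoli theorem, $\mathcal W$ is totally bounded.

\begin{lemma}\label{lem:tangent}
Let $\gamma,\wt\gamma$ be bounded curves, let $l$ be the larger of their lengths, and suppose that $\|\gamma\circ\tau-\wt\gamma\|_\infty\le\rho\le l/8$. Then both speeds lie in $[l/12,3l]$, and $\|\mathbf t_\gamma\circ\tau-\mathbf t_{\wt\gamma}\|_\infty\le C(\rho/l)^{1/2}$.
\end{lemma}
\begin{proof}
The chord of the longer curve is at least $l/2$, so the chord of the other is at least $l/4$. This gives the speeds. Let $\eta=(\rho/l)^{1/2}$ and let $J\subset[0,1]$ have length $\eta$. The chord of $\wt\gamma$ over $J$ has length in $[\eta l/24,3\eta l]$, and the chord of $\gamma$ over $\tau J$ differs from it, as a vector, by at most $2\eta^2l$. Hence $|\tau J|\le C\eta$, and the directions of the two chords differ by at most $C\eta$. Each direction is within $C\eta$ of all unit tangents on the corresponding interval.
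\end{proof}

\begin{lemma}\label{lem:embed}
For $u\in\mathcal C^\alpha(\wh M)$ we have $|\langle u,W\rangle-\langle u,\wt W\rangle|\le C\|u\|_\alpha\operatorname{dist}(W,\wt W)^{1/2}$.
\end{lemma}
\begin{proof}
We may assume that $\|u\|_\alpha=1$ and $\operatorname{dist}(W,\wt W)<d\le1$. Choose $\tau$ with $\|g\circ\tau-\wt g\|_\infty\le d$ and $\|\gamma\circ\tau-\wt\gamma\|_\infty\le\rho:=d^{2/\alpha}$. If $l\le8\rho^{1/2}$, both terms are at most $8d$ in modulus. Otherwise put $V=g\,(u\circ\wh\gamma)\,\mathbf t_\gamma$, so that $\langle u,W\rangle=\int V\cdot\d\gamma$ and $\|V\|_\alpha\le C$, and define $\wt V$ likewise. The difference equals
$$\int(V\circ\tau-\wt V)\cdot\d\wt\gamma+\int V\cdot\d(\gamma-\wt\gamma\circ\tau^{-1}).$$
By Lemma~\ref{lem:tangent} the first integral is $O(d+\rho^{\alpha/4})=O(d^{1/2})$. In the second, replace $V$ by a smooth $V_\rho$ with $\|V-V_\rho\|_\infty\le C\rho^\alpha$ and $\|V_\rho'\|_\infty\le C\rho^{\alpha-1}$, and integrate by parts. This gives $O(\rho^\alpha)$.
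\end{proof}

Let $|u|_w=\sup_{\mathcal W}|\langle u,W\rangle|$, and let $\|u\|$ be the sum of $|u|_w$ and the $\beta$-H\"older constant of $W\mapsto\langle u,W\rangle$. We define $\cB$ as the closure of $\mathcal C^\alpha(\wh M)$ in the space of $\beta$-H\"older functions on $\mathcal W$. Since $\beta<1/2$, bounded subsets of $\mathcal C^\alpha(\wh M)$ are relatively compact in $\cB$, so $\cB$ is separable. The unit ball of $\cB$ is totally bounded for $|\cdot|_w$. By homogeneity, if $\gamma,\wt\gamma$ are admissible and $\|g\|_\alpha,\|\wt g\|_\alpha\le H$, then for every $\tau$
\begin{equation}\label{eq:basic}
|\langle u,(\gamma,g)\rangle-\langle u,(\wt\gamma,\wt g)\rangle|\le\|u\|\Big(H\,\|\gamma\circ\tau-\wt\gamma\|_\infty^{t}+H^{1-\beta}\,\|g\circ\tau-\wt g\|_\infty^\beta\Big).
\end{equation}
If $w=e^{S_n\phi(\omega,\gamma(\cdot))}$ and the intervals $J$ partition $[0,1]$, a change of variables gives
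\begin{equation}\label{eq:split}
\langle\cL^n_\omega u,(\gamma,g)\rangle=\sum_J\big\langle u,\big((T^n_\omega\gamma)_J,(gw)_J\big)\big\rangle .
\end{equation}

\subsection{The Lasota--Yorke inequality}
The next lemma slides one curve along another so that, at time $n$, only the transverse displacement remains.

\begin{lemma}\label{lem:match}
For each $n$ there is $\rho_n>0$ with the following property. Let $\omega\in\Omega$, and let $\gamma,\wt\gamma$ be admissible with $\|\gamma\circ\tau-\wt\gamma\|_\infty\le\rho\le\rho_n$. There are an increasing homeomorphism $\sigma$ of $[0,1]$ with $\|\sigma-\tau\|_\infty\le Ce^{3\Lambda n}\rho$, and intervals $X_0,X_1\subset[0,1]$, such that
\begin{enumerate}
\item[(i)] $\gamma(\sigma X_i)\cup\wt\gamma(X_i)\subset B^\omega_n(\wt\gamma(i),\e)$ for $i=0,1$;
\item[(ii)] for $s\notin X_0\cup X_1$ we have $|T^n_\omega\gamma(\sigma s)-T^n_\omega\wt\gamma(s)|\le2\rho\,e^{S_nb}$, where $S_nb$ may be evaluated at the tangent line of $\gamma$ at $\sigma s$ or at that of $\wt\gamma$ at $s$.
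\end{enumerate}
\end{lemma}
\begin{proof}
If both curves have length at most $\e e^{-\Lambda n}/2$, take $\sigma=\tau$ and $X_0=X_1=[0,1]$. Otherwise put $\zeta=T^n_\omega\gamma$ and $\wt\zeta=T^n_\omega\wt\gamma$. By Lemma~\ref{lem:tangent} their speeds are at least $v=\e e^{-2\Lambda n}/24$, and $\mathbf t_\zeta\circ\tau-\mathbf t_{\wt\zeta}=O_n(\rho^{1/2})$. Their second derivatives are $O_n(1)$. Put $\eta=4e^{\Lambda n}\rho/v$ and
$$G(s,y)=(\zeta(y)-\wt\zeta(s))\cdot\mathbf t_\zeta(y).$$
If $\rho_n$ is small and $|y-\tau s|\le\eta$, then
$$\partial_yG=|\zeta'(y)|+O_n(\rho)\ge v/2,\qquad\partial_sG<0,\qquad|G(s,\tau s)|\le e^{\Lambda n}\rho .$$
So, for $\tau s\in[\eta,1-\eta]$, there is a unique $y=\sigma s$ within $\eta$ of $\tau s$ with $G(s,y)=0$, and in fact $|\sigma s-\tau s|\le\eta/2$. By the implicit function theorem $\sigma$ is continuous and strictly increasing. Extend it affinely to $X_0=\tau^{-1}[0,\eta]$ and $X_1=\tau^{-1}[1-\eta,1]$, fixing $0$ and $1$. Then $\|\sigma-\tau\|_\infty\le2\eta$. The sets in (i) lie within $O_n(\rho)$ of $\wt\gamma(i)$, which proves (i).

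For (ii), let $x=\gamma(\sigma s)$ and $\wt x=\wt\gamma(s)$. Then $\wt x-x=z+O_n(\rho^2)$ for some $z\in T_xM$ of norm $O_n(\rho)$. We have $|\wt x-\gamma(\tau s)|\le\rho$, while $\gamma(\tau s)-x$ is parallel to $\gamma'(\sigma s)$ up to $O_n(\rho^2)$. Hence the component of $z$ normal to $\gamma'(\sigma s)$ has norm at most $\rho+O_n(\rho^2)$. By the choice of $\sigma$, the vector $T^n_\omega\wt x-T^n_\omega x=\mathrm D_xT^n_\omega z+O_n(\rho^2)$ is orthogonal to $\zeta'(\sigma s)$. Its norm is therefore at most $\rho\,e^{S_nb(\omega,\wh\gamma(\sigma s))}+O_n(\rho^2)$. Since $S_nb\ge-\Lambda n$ and the two values of $S_nb$ differ by $O_n(\rho^{1/2})$, this proves (ii).
\end{proof}

\begin{proposition}\label{prop:LY}
For $n\in m\N$, $n>0$, and $u\in\mathcal C^\alpha(\wh M)$ we have $\|\cL^n_\omega u\|\le R_n(\omega)\|u\|+C_n|u|_w$, where
$$R_n=Cn^{1/\alpha}\Big(Z_n(\cdot,tb)+e^{(\delta+4\Lambda t)n}U_n+Z_n(\cdot,0)^{1-\alpha/2}\,U_n^{\alpha/2}\Big).$$
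\end{proposition}
\begin{proof}
By \eqref{eq:crude} and \eqref{eq:split}, $|\cL^n_\omega u|_w\le C_n|u|_w$. It is therefore enough to bound $|\langle\cL^n_\omega u,W\rangle-\langle\cL^n_\omega u,\wt W\rangle|$ by $R_n\|u\|d^\beta$ when $\operatorname{dist}(W,\wt W)<d$ and $d$ is smaller than a threshold depending only on $n$.

\step{1}{We cut the two curves into matched pieces.}

Choose $\tau$ with $\|\gamma\circ\tau-\wt\gamma\|_\infty\le\rho:=d^{2/\alpha}$ and $\|g\circ\tau-\wt g\|_\infty\le d$. Note that $\rho^\alpha=d^2$ and $\rho^t=d^\beta$. Take $\sigma$ from Lemma~\ref{lem:match}, and let $w,\wt w$ be the weights in \eqref{eq:split}. For small $d$,
\begin{equation}\label{eq:close}
\|g\circ\sigma-\wt g\|_\infty\le d+C_nd^2\le2d,\qquad\|w\circ\sigma-\wt w\|_\infty\le C_nd^2 .
\end{equation}
Cut every interval of $\cP_n(\omega,\gamma)$ and $\cP_n(\omega,\wt\gamma)$ into $\lceil n^{1/\alpha}\rceil$ equal parts, obtaining partitions $\cP$ and $\wt\cP$. Let $\mathcal Q$ be the common refinement of $\sigma^{-1}\cP$ and $\wt\cP$. Each $J\in\mathcal Q$ shares its left endpoint with an interval $I(J)\supset J$ of one of these two partitions, and $J\mapsto I(J)$ is injective.

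Put $\zeta=T^n_\omega\gamma$ and $\wt\zeta=T^n_\omega\wt\gamma$. For $J\in\mathcal Q$ the curves $\zeta_{\sigma J}$ and $\wt\zeta_J$ are admissible. By \eqref{eq:split}, the quantity to be bounded is at most $\sum_JD_J$, where
$$D_J=\big|\langle u,(\zeta_{\sigma J},(gw)_{\sigma J})\rangle-\langle u,(\wt\zeta_J,(\wt g\wt w)_J)\rangle\big| .$$

\step{2}{We estimate one pair.}

Put $H_J=\max_J\wt w$, $l_J=|J|+|\sigma J|$ and $\rho_J=\max_J|\zeta\circ\sigma-\wt\zeta|$. Note that $1/C_n\le H_J\le C_n$. By (P3) and \eqref{eq:close}, both $\|w_{\sigma J}\|_\alpha$ and $\|\wt w_J\|_\alpha$ are at most $CH_J$. Let $c_J$ be a value of $\wt g$ on $J$, and write $g=c_J+(g-c_J)$ and $\wt g=c_J+(\wt g-c_J)$.

By \eqref{eq:basic}, the constant parts contribute at most $\|u\|(CH_J\rho_J^t+C_nd^{2\beta})$. The remaining test functions have norm at most $CH_J(l_J^\alpha+d)$, and at matched points they differ by at most $CH_Jd$. Applying \eqref{eq:basic} again and using $\beta\le1/2$, we obtain
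$$D_J\le\|u\|\Big(CH_J\rho_J^t+CH_J\,l_J^{\alpha/2}d^\beta+C_nd^{2\beta}\Big).$$

\step{3}{We sum over the pairs.}

If $J$ does not meet $X_0\cup X_1$, then Lemma~\ref{lem:match}(ii) and (P3) bound $H_J\rho_J^t$ by $Cd^\beta$ times the maximum of $e^{S_n(\phi+tb)}$ over either of the two pieces. By the injectivity of $I(\cdot)$ and Lemma~\ref{lem:Z}, these terms add up to at most $Cn^{1/\alpha}Z_n(\omega,tb)\,d^\beta$.

By Lemma~\ref{lem:match}(i) and (P2), at most $Cn^{1/\alpha}e^{\delta n}$ intervals $J$ meet $X_0\cup X_1$. For them we use $H_J\le U_n$ and $\rho_J\le Ce^{4\Lambda n}\rho$, which gives the second term of $R_n$.

Since $\sum l_J=2$ and $\sum H_J\le Cn^{1/\alpha}Z_n(\omega,0)$, H\"older's inequality gives
$$\sum_JH_J\,l_J^{\alpha/2}\le\Big(\sum_JH_J\Big)^{1-\alpha/2}\Big(\sum_JH_Jl_J\Big)^{\alpha/2}\le Cn^{1/\alpha}Z_n(\omega,0)^{1-\alpha/2}\,U_n^{\alpha/2}.$$
Finally $\#\mathcal Q\le C_n$, so the terms $C_nd^{2\beta}$ add up to less than $U_nd^\beta$ for small $d$.
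\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
Item (1) is clear. Item (2) follows from \eqref{eq:basic} and $\langle\varphi u,(\gamma,g)\rangle=\langle u,(\gamma,g\cdot\varphi\circ\gamma)\rangle$. For (3), given $\tau$, cut $[0,1]$ into at most $2N_1$ intervals $J$ with $|J|,|\tau J|\le1/N_1$, and apply \eqref{eq:crude}, \eqref{eq:split} and \eqref{eq:basic}. This gives $\|\cL_\omega\|\le C$. Measurability holds because $\cB$ is separable, $\omega\mapsto\langle\cL_\omega u,W\rangle$ is measurable, and the norm can be computed on a countable dense subset of $\mathcal W$.

We prove (4), starting with Hennion's argument \cite{He}. The unit ball of $\cB$ is covered by finitely many subsets of arbitrarily small $|\cdot|_w$-diameter. So Proposition~\ref{prop:LY} gives $\|\cL^n_\omega\|_{\rm ic}\le2R_n(\omega)$. By Theorem~\ref{thm:gap}, \eqref{eq:U} and \eqref{eq:parameters},
$$\kappa\le\max\{-\delta,\ \delta+4\Lambda t-\Delta,\ \delta-\alpha\Delta/2\}=-\delta .$$
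By (1) and Corollary~\ref{cor:exist}, $\lambda\ge\ell(0)\ge0$. In particular Theorem~\ref{thm:MET} applies.

Suppose that $\lambda>0$. By density, $\Pi_\omega$ maps the span of a fixed countable subset of $\mathcal C^\alpha(\wh M)$ onto $E_\omega$. So there are $N$ and a set $\Omega'$ of positive measure on which each $e\in E_\omega$ equals $\Pi_\omega u$ for some $u$ with $\|u\|_\alpha\le N\|e\|$. Take a typical $\omega$ and $e\in E_\omega$. Whenever $\theta^n\omega\in\Omega'$, write $\cL^{-n}_\omega e=\Pi_{\theta^n\omega}u_n$ with $\|u_n\|_\alpha\le e^{-\lambda n+o(n)}$. As $\lambda'<\lambda$, we get $\cL^n_\omega u_n\to e$ in $\cB$ along these times. If $(\gamma,g)\in\mathcal W$ and $\gamma$ is $\mathcal C^\infty$, then Corollary~\ref{cor:exist} gives
$$|\langle\cL^n_\omega u_n,(\gamma,g)\rangle|\le\|u_n\|_\infty\, L_n(\omega,\gamma,0)\to0,$$
so $\langle e,(\gamma,g)\rangle=0$. For a general $(\gamma,g)\in\mathcal W$, the value $\langle e,(\gamma,g)\rangle$ is the sum of the values on the two halves. Each half satisfies the inequalities defining admissibility strictly, so it is a $\mathcal C^r$ limit of $\mathcal C^\infty$ admissible curves. Hence $e=0$, contradicting $E_\omega\ne\{0\}$.
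\end{proof}

\section{Equilibrium states and the top Oseledets space}\label{sec:5}

Let $\Pi_\omega$ and $E_\omega$ be given by Theorems~\ref{thm:MET} and~\ref{thm:qc}, and put $Q_\omega=\Id-\Pi_\omega$. We identify $\varphi\in\cC$ with the operator of multiplication by $\varphi$, and define its \emph{compression}
$$[\varphi]_\omega=\Pi_\omega\,\varphi|_{E_\omega}\in\operatorname{End}(E_\omega).$$
Let $\cA_\omega$ and $\cN_\omega$ be the range and the kernel of $\varphi\mapsto[\varphi]_\omega$. Let $V_\omega\subset\cC^*$ be the space of functionals that vanish on $\cN_\omega$; its dimension is at most $(\dim E_\omega)^2$. The purpose of this section is to prove the following.

\begin{theorem}\label{thm:V}
If $\mu$ is an ergodic relative equilibrium state of $\phi$, then $\mu_\omega\in V_\omega$ for a.e.\ $\omega$.
\end{theorem}

From the definition of $\cL_\omega$,
\begin{equation}\label{eq:module}
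\cL^n_\omega(\varphi u)=(\varphi\circ T^n_\omega)\,\cL^n_\omega u,\qquad\text{and hence}\qquad[\varphi\circ T^n_\omega]_\omega=\cL^n_\omega\,[\varphi]_{\theta^n\omega}\,\cL^{-n}_\omega .
\end{equation}
As $T_\omega$ is a diffeomorphism, $\cN_\omega=\cN_{\theta\omega}\circ T_\omega$.

These objects are measurable in the following sense. From a dense sequence $(\varphi_k)$ in $\cC$, select greedily those terms whose compressions form a basis of $\cA_\omega$. The coordinates of $[\varphi]_\omega$ in this basis are measurable in $\omega$, and they form a basis of $V_\omega$. Subtracting from each $\varphi_k$ the combination of selected terms with the same compression, we get countably many measurable sections that are dense in each $\cN_\omega$.

\begin{lemma}\label{lem:K0}
There are $c_0>0$ and a tempered $K_0\ge1$ such that, for a.e.\ $\omega$ and all $n\ge0$,
$$\|\Pi_\omega\|\le K_0(\omega),\qquad\|\cL^n_\omega Q_{\theta^n\omega}\|\le K_0(\omega)e^{-2c_0n},\qquad\|\cL^{-n}_\omega\|\le K_0(\omega)e^{c_0n},$$
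and every $A\in\cA_\omega$ equals $[\varphi]_\omega$ for some $\varphi\in\cC$ with $\|\varphi\|_\alpha\le K_0(\omega)\|A\|$.
\end{lemma}
\begin{proof}
Take $3c_0<-\lambda'$. The suprema over $n\ge0$ of $e^{3c_0n}\|\cL^n_\omega|_{\ker\Pi}\|$, of $e^{-c_0n}(1+\|\Pi_{\theta^n\omega}\|)$ and of $e^{-c_0n}\|\cL^{-n}_\omega\|$ are finite by Theorem~\ref{thm:MET}, and tempered by Lemma~\ref{lem:tempered}. The function $R(\omega)=\sup\{\operatorname{dist}(\varphi,\cN_\omega);\ \|[\varphi]_\omega\|\le1\}$ is finite because $\cN_\omega$ has finite codimension. By \eqref{eq:module}, $R(\omega)\le C\|\cL^{-1}_\omega\|R(\theta\omega)$, so $R$ is tempered too. Sums and products of tempered functions are tempered.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:V}]
Fix $N\ge1$ and let $\Omega_N=\{K_0\le N\}$. Let $\psi_\omega\in\cN_\omega$ be a measurable section with $\|\psi_\omega\|_\alpha\le1$ that vanishes outside $\Omega_N$. We show that $\int\psi\,\d\mu\le0$. This suffices: any measurable section can be multiplied by $\operatorname{sign}(\int\psi_\omega\,\d\mu_\omega)\,\mathbf 1_{\Omega_N}/(1+\|\psi_\omega\|_\alpha)$, and countably many sections are dense.

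Multiplication by $1+z\psi_\omega$ does not change the cocycle on $E$ to first order in $z$. When $\dim E>1$, however, an error of order $z^2$ could move the top exponent by much more than $z^2$. We therefore correct the multiplier so that the cocycle on $E$ is not changed at all.

Choose $n_0$ with $N^2e^{-c_0n_0}\le\frac14$. In this proof $C$ may depend on $N$, and $z>0$ is small in terms of $N$. Fix a typical $\omega$, an integer $n$, and times $0\le n_1<\dots<n_q<n$ at which the orbit of $\omega$ visits $\Omega_N$, with $n_{i+1}-n_i\ge n_0$ for $i<q$. Put $n_{q+1}=n$. A subscript $i$ refers to the fibre over $\theta^{n_i}\omega$, and
$$\cL_i=\cL^{n_{i+1}-n_i}_{\theta^{n_i}\omega},\qquad T_i=T^{n_{i+1}-n_i}_{\theta^{n_i}\omega}.$$

\step{1}{There are functions $w_i=1+z\psi_i+\chi_i\in\cC$, with $\|\chi_i\|_\alpha\le Cz^2$, such that the products defined by $\Phi_{q+1}=1$ and $\Phi_i=w_i\cdot\Phi_{i+1}\circ T_i$ satisfy
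$$\Phi_i|_{E_i}=\Id+G_i,\qquad\Pi_iG_i=0,\qquad\|G_i\|\le8C_0z .$$}

We argue by downward induction from $G_{q+1}=0$. By \eqref{eq:module}, multiplication by $\Phi_{i+1}\circ T_i$ acts on $E_i$ as $\Id+G'$, where $G'=\cL_iG_{i+1}\cL_i^{-1}$. Here $\Pi_iG'=0$, and Lemma~\ref{lem:K0} gives $\|G'\|\le\frac14\|G_{i+1}\|\le2C_0z$. The key observation is that for every $\varphi\in\cC$,
$$\Pi_i\,\varphi\,G'=[\varphi\cdot\Phi_{i+1}\circ T_i]_i-[\varphi]_i\in\cA_i .$$
Starting from $\varphi_0=z\psi_i$, Lemma~\ref{lem:K0} therefore provides functions $\varphi_k\in\cC$ with
$$[\varphi_{k+1}]_i=-\Pi_i\,\varphi_k\,G',\qquad\|\varphi_{k+1}\|_\alpha\le2N^2C_0^2z\,\|\varphi_k\|_\alpha .$$
Put $\chi_i=\sum_{k\ge1}\varphi_k$. Then $\|\chi_i\|_\alpha\le Cz^2\le z$ and
$$\Pi_i(w_i-1)(\Id+G')=\sum_{k\ge0}\big([\varphi_k]_i-[\varphi_{k+1}]_i\big)=z[\psi_i]_i=0 .$$
So $G_i=G'+(w_i-1)(\Id+G')$ satisfies $\Pi_iG_i=0$ and $\|G_i\|\le2C_0z+4C_0z$.

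\step{2}{We have $\big\|\prod_i(w_i\circ T^{n_i}_\omega)\cdot\cL^n_\omega1\big\|\le e^{o(n)}$, uniformly in the choice of the times.}

Let $u_{q+1}=1$ and $u_i=w_i\cL_iu_{i+1}$. By \eqref{eq:module}, the vector to be estimated is $\cL^{n_1}_\omega u_1$. Write $u_i=\Phi_ie_i+f_i$ with $e_i=\Pi_iu_i$. By Step 1, $f_i\in\ker\Pi_i$. With $y_i=\cL_if_{i+1}\in\ker\Pi_i$ we have $u_i=\Phi_i\cL_ie_{i+1}+w_iy_i$, and so
$$e_i=\cL_ie_{i+1}+\Pi_i(w_i-1)y_i,\qquad f_i=w_iy_i-\Phi_i\Pi_i(w_i-1)y_i .$$
For small $z$ this gives $\|f_i\|\le2\|y_i\|$. Moreover $\|y_q\|\le N\|1\|$, and $\|y_i\|\le\frac14\|f_{i+1}\|$ for $i<q$. Hence $\|y_i\|,\|f_i\|\le C$ for all $i\le q$.

Let $D_n=\max_{j\le n}\|\cL^{\pm j}_\omega\|$, which is $e^{o(n)}$ because $\lambda=0$. The vector
$$\cL^{n_1}_\omega e_1=\Pi_\omega\cL^n_\omega1+\sum_{i=1}^q\cL^{n_i}_\omega\,\Pi_i(w_i-1)y_i$$
has norm at most $CK_0(\omega)nD_n$. Thus $\|e_1\|\le CK_0(\omega)nD_n^2$ and $\|\cL^{n_1}_\omega u_1\|\le CK_0(\omega)nD_n^3$. The case $q=0$ is immediate.

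\step{3}{We conclude.}

Pointwise, $w_i\ge e^{z\psi_i-Cz^2}$. By Step 2 and Theorem~\ref{thm:qc}(1), uniformly over admissible $\gamma$,
$$\int_0^1\exp\Big(S_n\phi+z\sum_i\psi\circ\Theta^{n_i}\Big)(\omega,\gamma(s))\ |(T^n_\omega\gamma)'(s)|\,\d s\le e^{Cz^2n+o(n)}.$$
Enumerate the visits to $\Omega_N$ before time $n$, and split them into $n_0$ classes according to their index modulo $n_0$. The last inequality applies to each class. Averaging over the classes and using convexity of the exponential, we get $\ell(z\psi/n_0)\le Cz^2$.

Since $h_\mu+\int\phi\,\d\mu=0$ and $h_\mu\ge\Delta$, Proposition~\ref{prop:pressure}(ii) gives $\frac z{n_0}\int\psi\,\d\mu\le Cz^2$. Divide by $z$ and let $z\to0$.
\end{proof}

\section{Proofs of Theorem A, Theorem C and Proposition~\ref{prop:example}}\label{sec:6}

Both theorems rest on the fact that compression is almost multiplicative on functions that are far apart in time. Indeed, by \eqref{eq:module} and Lemma~\ref{lem:K0}, for $\varphi,\psi\in\cC$,
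\begin{equation}\label{eq:almost}
\begin{split}
\big\|[\varphi\cdot\psi\circ T^n_\omega]_\omega-[\varphi]_\omega[\psi\circ T^n_\omega]_\omega\big\|&=\big\|\Pi_\omega\,\varphi\,\cL^n_\omega Q_{\theta^n\omega}\,\psi\,\cL^{-n}_\omega\big\|\\
&\le C_0^2K_0(\omega)^3e^{-c_0n}\|\varphi\|_\alpha\|\psi\|_\alpha .
\end{split}
\end{equation}
For $v\in\cC^*$ we write $\varphi v=v(\varphi\,\cdot)$ and $T^n_*v=v(\,\cdot\circ T^n_\omega)$. Note that $T^n_*V_\omega=V_{\theta^n\omega}$. Each $v\in V_\omega$ has the form $v(\varphi)=\bar v([\varphi]_\omega)$ for a linear functional $\bar v$ on $\cA_\omega$ of norm at most $K_0(\omega)\|v\|$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Existence was proved in Corollary~\ref{cor:exist}. Distinct ergodic measures are mutually singular, so the fibre measures of any finite family of them are almost surely linearly independent. By Theorem~\ref{thm:V}, there are at most $(\dim E_\omega)^2$ ergodic equilibrium states. Fix one of them, $\mu$.

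\step{1}{For $v\in V_\omega$ and $\varphi\in\cC$ there is $v_\varphi\in V_\omega$, equal to $0$ if $\varphi\in\cN_\omega$, such that
$$\|v_\varphi\|\le C(\omega)\|v\|\|\varphi\|_\alpha,\qquad\|T^n_*(\varphi v-v_\varphi)\|\le C(\omega)e^{-c_0n}\|v\|\|\varphi\|_\alpha .$$}

Extend $\bar v$ to $\operatorname{End}(E_\omega)$ with the same norm, put $v_\varphi(\psi)=\bar v([\varphi]_\omega[\psi]_\omega)$, and apply \eqref{eq:almost}.

\step{2}{Let $V^0_\omega=\{v\in V_\omega;\ \|T^n_*v\|\to0\}$. There is $c_1>0$ such that $\|T^n_*v\|\le C(\omega)e^{-c_1n}\|v\|$ for a.e.\ $\omega$ and all $v\in V^0_\omega$.}

This is a known property of finite-dimensional cocycles (compare \cite{BP}). Give $V^0_\omega$ the norm $|v|_\omega=\sup_{n\ge0}\|T^n_*v\|$. For these norms, $T^n_*:V^0_\omega\to V^0_{\theta^n\omega}$ has operator norm at most $1$. This operator norm is measurable by the measurable projection theorem, and it tends to $0$ because $V^0_\omega$ is finite-dimensional. So for some $k$ the norm of $T^k_*$ is at most $\frac12$ on a set $\Omega'$ of positive measure. For large $n$, a typical orbit visits $\Omega'$ at no fewer than $n\PP(\Omega')/2k$ times in $[0,n-k]$ that are $k$ apart. The claim follows.

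\step{3}{Let $H_\omega$ be the orthogonal complement of $\cN_\omega$ in $L^2(\mu_\omega)$. Then $H_\omega$ consists of the functions that are constant on the atoms of a finite partition.}

The map $h\mapsto h\mu_\omega$ embeds $H_\omega$ in $V_\omega$, so $H_\omega$ is finite-dimensional. It contains the constants by Theorem~\ref{thm:V}, and $H_\omega=H_{\theta\omega}\circ T_\omega$. The Gram--Schmidt process gives an orthonormal basis of $H_\omega$ that is measurable in $(\omega,x)$.

We claim that $h\in H_\omega$ implies $|h|\in H_\omega$. Fix $\eta>0$. The unit sphere of $H_\omega$ is compact, so there is a finite measurable $R_\eta(\omega)$ such that, for every unit vector $h\in H_\omega$, the function $|h|$ is within $\eta$ in $L^2(\mu_\omega)$ of an element of $\cC$ of norm at most $R_\eta(\omega)$. By recurrence, $R_\eta(\theta^n\omega)$ is almost surely bounded along a subsequence. Let $h\in H_\omega$ be a unit vector. Applying this to $h\circ(T^n_\omega)^{-1}$, we obtain along the subsequence a bounded sequence $\psi_n\in\cC$ with $\||h|-\psi_n\circ T^n_\omega\|_{L^2(\mu_\omega)}\le\eta$. For $\varphi\in\cN_\omega$, Step 1 with $v=\mu_\omega$ shows that $\int\varphi\cdot\psi_n\circ T^n_\omega\,\d\mu_\omega\to0$. Hence $|\int\varphi|h|\,\d\mu_\omega|\le\eta\|\varphi\|_\infty$, and the claim follows as $\eta\to0$.

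Consequently $H_\omega$ contains $\min\{1,k(h-y)^+\}$ for all $k>0$ and $y\in\R$, and therefore the limit $\mathbf 1_{\{h>y\}}$. The sets whose indicators lie in $H_\omega$ thus form a finite algebra modulo null sets, and the indicators of its atoms span $H_\omega$.

\step{4}{We prove item \textup{(1)}.}

The map $T_\omega$ sends atoms to atoms and preserves their measure. So the $\mu_\omega$-measure of the atom containing $x$ is a $\Theta$-invariant function, and by ergodicity it equals a constant $1/p$. The atoms are the level sets of the measurable basis of Step 3, and ordering its values lexicographically labels them measurably as $A^1_\omega,\dots,A^p_\omega$. This gives (1). Note that $\mu^i_\omega\in V_\omega$, because $\mathbf 1_{A^i_\omega}\in H_\omega$.

\step{5}{We prove item \textup{(2)}.}

If $f\in L^2(\mu_\omega)$ is orthogonal to $H_\omega$, then $\|T^n_*(f\mu_\omega)\|\to0$. Indeed, $f$ is an $L^2$ limit of elements of $\cN_\omega$, for which this holds by Step 1, and always $\|T^n_*(f\mu_\omega)\|\le\|f\|_{L^2(\mu_\omega)}$.

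Let $v=\mu^i_\omega$, and let $\varphi\in\cC$ satisfy $\int\varphi\,\d\mu^i_\omega=0$. The function $f=p\,\varphi\mathbf 1_{A^i_\omega}$ is orthogonal to $H_\omega$, and $\varphi v=f\mu_\omega$. Hence $\|T^n_*(\varphi v)\|\to0$, and Step 1 shows that $v_\varphi\in V^0_\omega$. With $c=\min\{c_0,c_1\}$, Steps 1 and 2 now give
$$\|T^n_*(\varphi\mu^i_\omega)\|\le C(\omega)e^{-cn}\|\varphi\|_\alpha .$$
Subtracting its mean from a general $\varphi$, we obtain (2) with a finite constant. Let $K(\omega)\ge2$ be the least such constant, over all $i$, all $n$ and all $\varphi,\psi\in\cC$. The correlation of $\varphi$ and $\psi$ at $(\omega,n+1)$ equals that of $\varphi\circ T_\omega^{-1}$ and $\psi$ at $(\theta\omega,n)$. Thus $K(\omega)\le CK(\theta\omega)$, and $K$ is tempered by Lemma~\ref{lem:tempered}.
\end{proof}

For the central limit theorem we need one more algebraic fact.

\begin{lemma}\label{lem:character}
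For a.e.\ $\omega$, the space $\cA_\omega$ is an algebra and each $\bar\mu^i_\omega$ is multiplicative on it.
\end{lemma}
\begin{proof}
Let $\varphi,\psi\in\cC$. By \eqref{eq:module}, the operator $\cL^{-n}_\omega[\psi]_\omega\cL^n_\omega$ belongs to $\cA_{\theta^n\omega}$, and its norm is at most $e^{o(n)}$. Lemma~\ref{lem:K0} gives $\psi_n\in\cC$ with $\|\psi_n\|_\alpha\le e^{o(n)}$ and $[\psi_n\circ T^n_\omega]_\omega=[\psi]_\omega$. By \eqref{eq:almost}, $[\varphi\cdot\psi_n\circ T^n_\omega]_\omega\to[\varphi]_\omega[\psi]_\omega$, so this product lies in $\cA_\omega$. By Theorem~\ref{thm:A}(2), the value of $\bar\mu^i_\omega$ on it is
$$\lim_n\int\varphi\cdot\psi_n\circ T^n_\omega\,\d\mu^i_\omega=\lim_n\int\varphi\,\d\mu^i_\omega\int\psi_n\circ T^n_\omega\,\d\mu^i_\omega=\bar\mu^i_\omega([\varphi]_\omega)\,\bar\mu^i_\omega([\psi]_\omega).$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
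Take $K'=KK_0^4$. After rescaling, $\|\psi_\omega\|_\alpha\le1/K'(\omega)$.

\step{1}{The variance converges.}

Let $\Gamma_k(\omega,i)$ be the covariance of $\psi_\omega$ and $\psi_{\theta^k\omega}\circ T^k_\omega$ under $\mu^i_\omega$. Then $|\Gamma_k|\le e^{-ck}$. The map $(\omega,i)\mapsto(\theta\omega,\pi_\omega(i))$ is a factor of $(\Theta,\mu)$, so it is ergodic for the product of $\PP$ with the uniform measure. Birkhoff's theorem for each $\Gamma_k$ gives $\sigma_n^2/n\to\int\Gamma_0+2\sum_{k\ge1}\int\Gamma_k=:\sigma^2$.

\step{2}{The moment generating function satisfies a renewal equation.}

We complexify all spaces. Fix a typical $\omega$, an index $i$, an integer $n$ and a small $z\in\mathbb C$. A subscript $j$ now refers to the fibre over $\theta^j\omega$. Put $\nu_j=(T^j_\omega)_*\mu^i_\omega$, $w_j=e^{z\psi_j}$, $\Phi_n=1$ and $\Phi_j=w_j\cdot\Phi_{j+1}\circ T_j$. Let $I_j=\int\Phi_j\,\d\nu_j$, so that $I_0=\int e^{zS_n\psi}\,\d\mu^i_\omega$ and $I_n=1$. By \eqref{eq:module},
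$$[\Phi_j]_j=\Pi_j\,w_j\,\cL_j\,w_{j+1}\cdots\cL_{n-2}\,w_{n-1}\,\cL_j^{-(n-1-j)}.$$
Insert $\Id=\Pi+Q$ to the right of each of $\cL_j,\dots,\cL_{n-2}$, and group the terms by the leftmost inserted $\Pi$. This gives
$$[\Phi_j]_j=\sum_{k=j}^{n-1}B_{jk}\,\big[\Phi_{k+1}\circ T_j^{k+1-j}\big]_j,$$
where
$$B_{jk}=\Pi_j\,w_j\,(\cL_jQ_{j+1}w_{j+1})\cdots(\cL_{k-1}Q_kw_k)\,\cL_j^{-(k-j)}.$$
The operators $B_{jk}$ do not depend on $n$. Taking $n=k+1$ and using Lemma~\ref{lem:character}, we see by induction on $k$ that $B_{jk}\in\cA_j$. Applying the multiplicative functional $\bar\nu_j$, we get
$$I_j=\sum_{k=j}^{n-1}b_{jk}\,I_{k+1},\qquad b_{jk}=\bar\nu_j(B_{jk}).$$

\step{3}{We estimate the coefficients and conclude.}

Clearly $|b_{jj}-1|\le C|z|$. For $k>j$, expand every $w_l=1+(w_l-1)$ in $B_{jk}$. A term vanishes unless the factor $w_l-1$ is chosen at both $l=j$ and $l=k$. Between consecutive chosen times $l<l'$ stands the operator $\cL_l^{l'-l}Q_{l'}$, of norm at most $K_0(\theta^l\omega)e^{-2c_0(l'-l)}$. The maps $\bar\nu_j$, $\Pi_j$ and $\cL_j^{-(k-j)}$ together contribute at most $CK_0(\theta^j\omega)^3e^{c_0(k-j)}$. Since $\|w_l-1\|_\alpha\le C|z|K_0(\theta^l\omega)^{-4}$, all powers of $K_0$ are absorbed, and for small $z$
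$$|b_{jk}|\le C|z|^2(1+C|z|)^{k-j}e^{-c_0(k-j)}\le C|z|^2e^{-c_0(k-j)/2}.$$

Put $\eta=1-e^{-c_0/4}$. If $|I_l/I_{l+1}-1|\le\eta$ for $j<l<n$, then $|I_{k+1}/I_{j+1}|\le e^{c_0(k-j)/4}$, and the renewal equation gives $|I_j/I_{j+1}-1|\le C|z|$. By downward induction there is $z_0>0$, independent of $n$, such that $|I_j/I_{j+1}-1|\le\eta$ for all $j$ and $|z|<z_0$.

Hence $\log I_0=\sum_j\log(I_j/I_{j+1})$ is holomorphic on $|z|<z_0$ and bounded there by $Cn$. Cauchy's estimates give
$$\log\int e^{zS_n\psi}\,\d\mu^i_\omega=ze_n+\tfrac12z^2\sigma_n^2+O(n|z|^3)\qquad(|z|\le z_0/2).$$
If $\sigma^2>0$, the characteristic function of $(S_n\psi-e_n)/\sigma_n$ is therefore $\exp(-y^2/2+O(|y|^3n^{-1/2}))$ for $|y|$ up to a small multiple of $\sqrt n$. Esseen's smoothing inequality completes the proof.
\end{proof}

We end with the application, using the anti-integrable limit of Aubry--Abramovici \cite{AA}.

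\begin{proof}[Proof of Proposition~\ref{prop:example}]
The maps $T_\omega$ satisfy \eqref{eq:skew}. Fix $\omega$, and let $f_j\in[-\frac12,\frac12]$ represent $f(\theta^j\omega)$. A real sequence $(x_j)_{j\in\mathbb Z}$ gives an orbit $(x_j,x_{j-1})$ whenever
$$\cos(2\pi x_j)=\frac{x_{j+1}-2x_j+x_{j-1}-f_j}k\quad\text{for all }j .$$
The function $\cos2\pi x$ maps each of $J_1=[\frac16,\frac13]$ and $J_2=[\frac23,\frac56]$ onto $[-\frac12,\frac12]$, with derivative of modulus at least $\pi\sqrt3$. Fix $(s_j)\in\{1,2\}^{\mathbb Z}$. On $\prod_jJ_{s_j}$ the right-hand side has modulus at most $11/(6k)<\frac12$. Applying the inverse branches of the cosine thus defines a self-map of $\prod_jJ_{s_j}$, with Lipschitz constant at most $4/(k\pi\sqrt3)<1$ in the supremum distance. Its fixed point is an orbit with itinerary $(s_j)$.

As $J_1$ and $J_2$ are at positive distance in $\mathbb S^1$, there is $\rho>0$ such that $(\omega,n,\rho)$-separated sets with $2^n$ elements exist for all $\omega$ and $n$. Theorem~\ref{thm:entropy}(i) gives $h_{\rm top}(\Theta\mid\PP)\ge\log2$.
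\end{proof}

\end{document}
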